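# An inverse theorem for the square norm, and popular differences for squares

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an inverse theorem, in every finite abelian group, for the directional Gowers norm that controls axis-parallel squares. We deduce that every subset of $[N]^2$ of density $\alpha$ contains at least $(\alpha^8-o(1))N^2$ axis-parallel squares with one common nonzero side length.

## 1. Introduction

Let $G$ be a finite abelian group and $f:G^2\to\mathbb C$. Write $T_gf(p)=f(p+g)$, $\Delta_gf=T_gf\cdot\bar f$, $\mathbb T=\mathbb R/\mathbb Z$ and $e(t)=e^{2\pi it}$. The density of squares of side $d$ is
$$S_f(d)=\mathbb E_{x,y}\,f(x,y)f(x+d,y)f(x,y+d)f(x+d,y+d).$$
Its average over $d$ is controlled by the *square norm*
$$\|f\|_*^8=\mathbb E_{p\in G^2,\ h,k,l\in G}\ \Delta_{(h,0)}\Delta_{(0,k)}\Delta_{(l,-l)}f(p).$$

### Previous results

**The inverse problem.** Austin [Au2] identified this norm as the first unresolved case of the inverse problem for directional Gowers norms, and studied functions of maximal or nearly maximal norm. He had earlier described the corresponding characteristic factors of $\mathbb Z^2$-systems, after passing to an extension [Au1]. Milićević [Mi] formulated an inverse conjecture over $\mathbb F_p^n$ and proved an inverse theorem for a different family of directional norms. Proving an inverse theorem for the square norm is Problem 4.5 of Peluse's survey [Pe].

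**Popular differences.** For a finite pattern $P\subset\mathbb Z^r$, let $\mathrm{pdd}_P(\alpha)$ be the largest $\gamma$ with the following property. Every subset of $[N]^r$ of density at least $\alpha$ contains $(\gamma-o(1))N^r$ translates of $dP$ for some $d\ne0$.

- For 3-term and 4-term progressions it equals $\alpha^3$ and $\alpha^4$ [Gr, GT2].
- For corners it is $\alpha^{4-o(1)}$ [Ma, FSSSZ, Be]. See [Ch] for an ergodic lower bound.
- It decays faster than every power of $\alpha$ for patterns with at least five points [BHK, FSSSZ], and for four planar points not in strictly convex position [SSZ].
- For squares, Sah, Sawhney and Zhao [SSZ] proved the upper bound $\alpha^{5-o(1)}$. The best lower bound they record comes from the multidimensional Szemerédi theorem, through hypergraph removal.

To my knowledge, no polynomial lower bound was known for any four-point pattern in the plane.

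### New results

A *Bohr set* of rank $|\Xi|$ and radius $\rho$ is a set $B(\Xi,\rho)=\{x:\|\xi(x)\|<\rho\text{ for all }\xi\in\Xi\}$, where $\Xi$ is a set of homomorphisms $G\to\mathbb T$. A map $\beta:B\times B\to\mathbb T$ is *locally bilinear* if it is additive in each variable whenever all arguments involved lie in $B$.

**Theorem A.** For every $\delta>0$ there is $\eta>0$ with the following property. Let $G$ be a finite abelian group, and let $f:G^2\to\mathbb C$ satisfy $|f|\le1$ and $\|f\|_*\ge\delta$. Then there are a Bohr set $B$ of rank at most $1/\eta$ and radius at least $\eta$, a locally bilinear $\beta$ on $B$, a point $p_0\in G^2$, and 1-bounded $a,b,c:G\to\mathbb C$ such that
$$\Big|\mathbb E_{x,y\in G}\,1_B(x)1_B(y)\,f(p_0+(x,y))\,a(x)b(y)c(x+y)\,e(\beta(x,y))\Big|\ge\eta .$$
If $G=\mathbb F_p^n$, one can take $B=G$ and $p_0=0$, with $\eta=\eta(\delta,p)$.

The last statement has the form predicted by [Mi, Conjecture 5].

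**Theorem B.** For every $\varepsilon>0$ there are $\eta>0$ and $N_0$ such that the following hold.

1. Let $|G|$ be odd, let $f:G^2\to[0,1]$ have mean $\alpha$, and let $\xi:G\to\mathbb T$ be a homomorphism. Then at least $\eta|G|$ elements $d$ satisfy $\|\xi(d)\|<\varepsilon$ and $S_f(d)\ge\alpha^8-\varepsilon$.
2. If $N\ge N_0$ and $A\subset[N]^2$ has density $\alpha$, then for some $d\neq0$ the set $A$ contains at least $(\alpha^8-\varepsilon)N^2$ squares of side $d$.
3. If $G=\mathbb F_2^n$ and $f:G^2\to[0,1]$ has mean $\alpha$, then at least $\eta|G|$ elements $d$ satisfy $S_f(d)\ge\alpha^{16}-\varepsilon$.

Thus
$$\alpha^8\le \mathrm{pdd}_{\rm square}(\alpha)\le\alpha^{5-o(1)}.$$
By the affine comparison in [SSZ, Proposition 2.2], $\mathrm{pdd}_P(\alpha)\ge c_P\alpha^8$ for every nondegenerate parallelogram $P\subset\mathbb Z^2$. We do not determine the optimal exponent, and our proofs give no explicit bounds for $\eta$ or $N_0$.

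### Method

We use the scheme of Ackelsberg, Bergelson and Best [ABB], which builds on work of Conze–Lesigne, Furstenberg–Weiss, Host–Kra and Frantzikinakis. One reduces to an abelian extension by arguments valid in any abelian group, and obtains a limit formula from a Mackey group. One then localises the difference near zero in the Kronecker factor and applies Cauchy–Schwarz.

In [ABB] the homomorphisms defining the pattern have images of finite index, which excludes squares. Here the base of the extension must contain arbitrary functions of $x$, $y$ and $x+y$. We work in an ultraproduct, as in [Sz], where the translation action is transitive. The use of measurable 3-cocycles is suggested by [Au1].

## 2. Preliminaries

From now on $G$ is an ultraproduct of finite abelian groups $G_n$, and $\mathbb E$ denotes integration against Loeb measure on $G^k$. Functions and $\sigma$-algebras are taken modulo null sets, and standard parts are suppressed. We use Łoś's theorem, Keisler's Fubini theorem, and the fact that bounded measurable functions have bounded internal representatives. We call $G$ *odd* if every $|G_n|$ is odd.

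For linear forms $L_i$, let $\sigma(L_1,\dots,L_j)$ be generated by the functions $u\circ L_i$ with $u$ measurable on $G$. On $G^2$ put
$$\mathcal P=\sigma(x,y),\qquad \mathcal W=\sigma(x,y,x+y).$$
Both are translation-invariant. Recall that the box norm, $\|f\|_\square^4=\mathbb E\,\Delta_{(h,0)}\Delta_{(0,k)}f$, vanishes exactly when $f\perp L^2(\mathcal P)$. For unimodular functions, $\phi\equiv\psi \bmod\mathcal A$ means that $\phi\bar\psi$ is $\mathcal A$-measurable.

Fubini's theorem has three consequences that we use often.

- **(F1)** A function invariant under every translation is constant. Hence countably many translates of any set of positive measure cover almost everything.
- **(F2)** If $\phi(p,u)$ is bounded and measurable, and $\phi(\cdot,u)$ lies in a closed subspace $V\subset L^2$ for almost every $u$, then $\mathbb E_u\phi(\cdot,u)\in V$. (Test against $V^\perp$.)
- **(F3)** Almost every slice of a $\sigma(L_1,\dots,L_j)$-measurable function is measurable with respect to the restricted forms.

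The *Kronecker algebra* $\mathcal K^k$ is generated by the internal characters of $G^k$, and $\mathcal K=\mathcal K^1$. Bohr sets in $G$ are defined by finitely many internal characters and a standard radius. They are $\mathcal K$-measurable, and finitely many translates of any one of them cover $G$.

We write $d\to0$ for convergence along the filter of Bohr sets. Approximation by characters shows that, for $\phi\in L^2(\mathcal K^k)$, we have $\|T_g\phi-\phi\|_2\to0$ as the coordinates of $g$ tend to $0$.

**Lemma 1.** Let $u,u_0,\dots,u_n$ be bounded measurable functions on $G$, and put $t_0=0$.

(a) The function $(t_1,\dots,t_n)\mapsto\mathbb E_z\prod_iu_i(z+t_i)$ is $\mathcal K^n$-measurable.

(b) If the translates of $u$ are precompact in $L^2$, then $u$ is $\mathcal K$-measurable.

*Proof.* If $v$ is bounded and orthogonal to $L^2(\mathcal K)$, Parseval's identity gives $\mathbb E_h|\langle T_hv,v\rangle|^2=0$.

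The squared $L^2$ norm of the function in (a) is $\mathbb E_h\prod_i\langle T_hu_i,u_i\rangle$. So we may replace each $u_i$ by $\mathbb E(u_i|\mathcal K)$, and for characters the claim is clear.

In (b), $v=u-\mathbb E(u|\mathcal K)$ also has precompact translates. For each $\varepsilon>0$, finitely many translates of $\{h:\|T_hv-v\|_2<\varepsilon\}$ cover $G$, so this set has positive measure. Since $\langle T_hv,v\rangle=0$ almost everywhere, $v=0$. ∎

**Lemma 2.** Let $\mathcal A$ be a translation-invariant $\sigma$-algebra on $G^2$. Suppose that $|\phi|=1$ and $T_g\phi\equiv\phi\bmod\mathcal A$ for every $g$. Then $\phi$ is either $\mathcal A$-measurable or orthogonal to $L^2(\mathcal A)$.

*Proof.* The function $\mathbb E(\phi|\mathcal A)\bar\phi$ is invariant, hence constant. ∎

### Bilinear phases

Let $\beta$ be internal and locally bilinear on $B(\Xi,\rho)$. Cover $G$ by finitely many translates $s_i+B(\Xi,\rho/100)$, with $s_1=0$. Put $x^\flat=x-s_i$, where the $i$th translate is the first to contain $x$. We call $x\mapsto x^\flat$ a *chart*. Its cells are $\mathcal K$-measurable, so
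$$\mathbb P_x\big((x+d)^\flat\ne x^\flat+d\big)\to0\quad\text{as }d\to0. \tag{1}$$
The *bilinear phase* associated with $\beta$ is $\Phi_\beta(x,y)=e(\beta(x^\flat,y^\flat))$.

**Lemma 3.**

(a) Modulo $\mathcal P$, the function $\Phi_\beta$ is unchanged by translation, by changing the chart, and by shrinking the Bohr set. Also modulo $\mathcal P$, we have $\Phi_\beta\Phi_{\beta'}\equiv\Phi_{\beta+\beta'}$ and $\Phi_\beta(x,-y)\equiv\overline{\Phi_\beta(x,y)}$.

(b) For each $t$, we have $\Phi_\beta(x,x+y+t)\equiv\Phi_\beta(x,y)\equiv\Phi_\beta(x+y+t,y)\bmod\mathcal W$.

(c) If $G$ is odd, then $\Phi_\beta(x/2,y)^2\equiv\Phi_\beta(x,y)\bmod\mathcal P$. Moreover, $\Phi_\beta\equiv\Phi_\omega\bmod\mathcal W$ for some *alternating* $\omega$, meaning that $\omega(x,x)=0$ and $\omega(y,x)=-\omega(x,y)$.

(d) If every $G_n$ is a vector space over one field $\mathbb F_p$, then $\Phi_\beta\equiv e(\beta')\bmod\mathcal P$ for some $\beta'$ that is bilinear on all of $G$.

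*Proof.* Let $\mathcal A\supset\mathcal P$. Suppose $X,Y:G^2\to B(\Xi,\rho/10)$ are such that $X-x$ and $Y-y$ take finitely many values, on $\mathcal A$-measurable sets. Then $X=x^\flat+s$ and $Y=y^\flat+t$ with $s,t$ piecewise constant. Expanding by bilinearity gives $e(\beta(X,Y))\equiv\Phi_\beta\bmod\mathcal A$.

This proves (a). For (b), take $X=x^\flat$ and $Y=(x+y+t)^\flat-x^\flat$, and note that $\beta(x^\flat,x^\flat)$ depends only on $x$. The other congruence is symmetric. For the first part of (c), take $X=2(x/2)^\flat$ and $Y=y^\flat$.

For the second part of (c), the form $\beta_0(x,y)=\beta(x/2,y)$ is locally bilinear on a smaller Bohr set, and $2\beta_0=\beta$ there. Put $\omega(x,y)=\beta_0(x,y)-\beta_0(y,x)$ and $Q(x)=\beta_0(x,x)$. Then
$$(\beta-\omega)(x^\flat,y^\flat)=Q(x^\flat+y^\flat)-Q(x^\flat)-Q(y^\flat),$$
which is $\mathcal W$-measurable.

For (d), shrink the Bohr set to a subspace and extend $\beta$ bilinearly. ∎

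## 3. The structure theorem

Let $\mathcal S$ be generated by $\mathcal W$ and all bilinear phases. By Lemma 3(a), the functions $w\Phi_\beta$ with $w\in L^\infty(\mathcal W)$ span a dense subspace of $L^2(\mathcal S)$. Call a bounded $f$ *null* if $\|f\|_*=0$.

**Theorem 4.** A bounded measurable $f$ on $G^2$ is null if and only if $\mathbb E(f|\mathcal S)=0$.

We prove the forward implication now. The seminorm $\|\cdot\|_*$ is at most $\|\cdot\|_8$, and it is unchanged on multiplying by a unimodular function $a(x)b(y)c(x+y)$. Hence null functions form a module over $L^\infty(\mathcal W)$.

If $f$ is null, then $\Delta_{(l,-l)}f\perp L^2(\mathcal P)$ for almost every $l$. Cauchy–Schwarz and Lemma 3(a) give
$$|\mathbb E f\bar\Phi_\beta|^2\le\mathbb E_l\,\mathbb E_p\,\Delta_{(l,-l)}f\cdot\overline{\Delta_{(l,-l)}\Phi_\beta}=0.$$
Applying this to $f\bar w$ shows that $\mathbb E(f|\mathcal S)=0$. The converse occupies the rest of the section.

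### 3.1 Frames

A *frame of rank $r$* is a measurable $U:G^2\to \mathrm U(r)$ such that $U(p+g)U(p)^*$ is $\mathcal W$-measurable for every $g$. It is *irreducible* if
$$\mathbb E(U_{ij}\overline{U_{kl}}\mid\mathcal W)=\delta_{ik}\delta_{jl}/r. \tag{2}$$
The next lemma is a version of the Furstenberg–Zimmer construction.

**Lemma 5.** If $f$ is not null, then $\langle f,wU_{ij}\rangle\ne0$ for some irreducible frame $U$, some $i,j$, and some $w\in L^\infty(\mathcal W)$.

*Proof.* Assume $|f|\le1$.

*Step 1: derivatives correlate with $\mathcal W$.* The cube defining $\|f\|_*$ has vertices
$$(x+\epsilon_1h+\epsilon_3l,\ y+\epsilon_2k-\epsilon_3l),\qquad \epsilon\in\{0,1\}^3.$$
Substitute $h=h'-x$, $k=k'-x-y$ and $l=l'+y$. For fixed $h',k',l'$, each of the six intermediate vertices depends on only one of $x$, $y$, $x+y$. The last vertex is $R(x,y)+t$, where $R(x,y)=(y,-x-y)$ and $t=(h'+l',k'-l')$ is uniformly distributed.

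Apply Cauchy–Schwarz in $(x,y)$ to remove the first vertex. The map $R$ permutes the forms $x,y,x+y$ up to sign, so in each finite group
$$\mathbb E_{g\in G_n^2}\max_{|a|,|b|,|c|\le1}\big|\mathbb E_{x,y}\,\Delta_gf(x,y)\,a(x)b(y)c(x+y)\big|\ge\|f\|_*^{16}. \tag{3}$$

*Step 2: a finite-dimensional space.* Let $\mathcal B$ be the $\sigma$-algebra of measurable $E\subset G^2\times G^2$ such that $\{p:(p+g,p)\in E\}\in\mathcal W$ for almost every $g$. It is invariant under exchanging the two points. By (F2), the composition of two bounded $\mathcal B$-measurable kernels is $\mathcal B$-measurable.

Put $K=\mathbb E(f\otimes\bar f\mid\mathcal B)$, a bounded Hermitian kernel. Choosing maximisers in (3) internally shows that $K\ne0$. The associated integral operator satisfies $\langle Kf,f\rangle=\|K\|_2^2>0$.

By (F2), the kernel of the operator $K^2$ lies in $L^2(G^2)\otimes L^2(G^2)$. So $K^2$ is Hilbert–Schmidt, and $K^2f\neq0$. Choose an eigenspace with nonzero eigenvalue that is not orthogonal to $f$. Let the row vector $F=(F_1,\dots,F_r)$ be an orthonormal basis of it. The $F_i$ are bounded.

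The projection onto this eigenspace is a Hilbert–Schmidt limit of polynomials in $K^2$ without constant term. Its kernel $P(q,p)=F(q)F(p)^*$ is therefore $\mathcal B$-measurable. For *every* $g$, it follows from (F2) that
$$F(p+g)F(p)^*=\mathbb E_u\,P(p+g,p+u)P(p+u,p) \tag{4}$$
is $\mathcal W$-measurable.

*Step 3: a frame.* Choose a countable set $\{g_i\}$ maximising $\mathbb E\dim V(p)$, where $V(p)=\mathrm{span}_i\,F(p+g_i)$. For each $g$, maximality gives $F(p+g)\in V(p)$ almost everywhere. By Fubini and the linear independence of the $F_i$, we have $V(p)=\mathbb C^r$ almost everywhere.

Apply Gram–Schmidt to the vectors $F(p+g_i)$, and use the resulting basis as the rows of $U(p)$. By (4), the coefficients are $\mathcal W$-measurable, $U$ is a frame, and $FU^*$ is $\mathcal W$-measurable. Since $F=(FU^*)U$, the function $f$ correlates with some $wU_{ij}$.

*Step 4: irreducibility.* If (2) fails, there is a constant Hermitian $M$ for which $S=\mathbb E(UMU^*|\mathcal W)$ is not scalar. The matrix $U^*SU$ is translation-invariant, hence constant. After multiplying $U$ on the right by a constant unitary, we have $S=UDU^*$ with $D$ constant, diagonal and nonscalar.

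Choose a $\mathcal W$-measurable unitary $V$ with $VSV^*=D$. Then $VU$ commutes with $D$, so it is block diagonal, and its blocks are frames of smaller rank. The original entries are $L^\infty(\mathcal W)$-combinations of entries of these blocks. Induct on the rank. ∎

### 3.2 Only frames of rank one contribute

Consider rectangles with vertices $p_{ij}=(x_i,y_j)$, where $(x_0,x_1,y_0,y_1)\in G^4$. Put
$$z_{ij}=x_i+y_j,\qquad \mathcal R=\sigma(x_i,y_j,z_{ij}),\qquad \square\phi=\phi(p_{00})\overline{\phi(p_{10})}\,\overline{\phi(p_{01})}\phi(p_{11}).$$
Let $\tau_l$ add $l$ to every $x_i$ and subtract $l$ from every $y_j$. Let $\mathcal I$ be the $\sigma$-algebra of $\tau$-invariant sets. Then $\mathbb E(\psi|\mathcal I)=\mathbb E_l\,\psi\circ\tau_l$, and
$$\|\phi\|_*^8=\|\mathbb E(\square\phi|\mathcal I)\|_2^2 .$$

**Lemma 6.**

(a) For bounded $\phi_{ij}$, we have $\mathbb E\big(\prod\phi_{ij}(p_{ij})\mid\mathcal R\big)=\prod\mathbb E(\phi_{ij}|\mathcal W)(p_{ij})$.

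(b) Suppose $\psi$ is bounded and measurable in the $\sigma$-algebra generated by $\mathcal R$ and by functions of the individual vertices $p_{00},p_{10},p_{01}$. Then $\mathbb E(\psi|\mathcal I)$ is $\mathcal R$-measurable.

(c) On any finite grid $(x_i,y_j)$, a bounded $\tau$-invariant function measurable in $\sigma(x_i,y_j,x_i+y_j)$ is measurable in $\sigma(x_i+y_j)$.

*Proof.* (a) Suppose $\phi_{00}\perp L^2(\mathcal W)$, and fix $x_1,y_1$. The other three factors, and all generators of $\mathcal R$, are $\mathcal W$-measurable functions of $p_{00}$. So the product is orthogonal to $L^2(\mathcal R)$. The other vertices are symmetric.

(b) It suffices to treat $\psi=\phi_0(p_{00})\phi_1(p_{10})\phi_2(p_{01})c(z_{11})$ with 1-bounded factors. The last factor is invariant and can be removed. The variable $x_1$ then occurs only in $\phi_1$, so
$$\|\mathbb E(\psi|\mathcal I)\|_2^2\le\mathbb E_{l,y}\big|\mathbb E_x\,\phi_1(x+l,y-l)\overline{\phi_1(x,y)}\big|.$$
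The right side is at most the squared box norm of $\phi_1$ in the coordinates $(y,x+y)$. We may therefore project $\phi_1$ onto $\sigma(y,x+y)$, and reduce to $\phi_1(p_{10})=b(y_0)c'(z_{10})$. Similarly, we reduce to $\phi_2(p_{01})=a(x_0)c''(z_{01})$. Now $\mathbb E(\psi|\mathcal I)$ is $c'(z_{10})c''(z_{01})$ times a function of $z_{00}$.

(c) Functions of $x_i+y_j$ are invariant. By Lemma 1(a), $\mathbb E_l\prod a_i(x_i+l)\prod b_j(y_j-l)$ is Kronecker-measurable in the differences of the variables $x_i,-y_j$. Every character of these differences is a product of characters of the $x_i+y_j$. ∎

**Lemma 7.** Every entry of an irreducible frame of rank $r\ge2$ is null.

*Proof.* Put $V'=U(p_{00})\otimes\overline{U(p_{10})}\otimes\overline{U(p_{01})}$ and $V=V'\otimes U(p_{11})$. For every $l$, the matrix $(V\circ\tau_l)V^*$ is $\mathcal R$-measurable. By (F2), each row of $\mathbb E(V|\mathcal I)$ has the form $v=\theta V$, with $\theta$ an $\mathcal R$-measurable row vector.

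Take the partial trace over the fourth tensor factor:
$$M=\mathrm{tr}_4(v^*v)=V'^*\,\mathrm{tr}_4(\theta^*\theta)\,V'.$$
The first expression shows that $M$ is $\tau$-invariant and has rank at most $r$. The second, with Lemma 6(b), then shows that $M$ is $\mathcal R$-measurable. By Lemma 6(a) and (2),
$$M=\mathbb E(M|\mathcal R)=r^{-3}|\theta|^2\,I_{r^3}.$$
Since $r^3>r$, this forces $\theta=0$. Thus $\mathbb E(V|\mathcal I)=0$, and each $\square U_{ij}$ is an entry of $V$. ∎

### 3.3 A cocycle equation

We need to solve two cocycle equations while keeping control of measurability.

**Lemma 8.** Let $t\in G^n$ be a variable, put $t_0=0$, and write $\mathcal V(z)=\sigma(z+t_0,\dots,z+t_n)$. All functions below are unimodular and measurable, and may depend on $t$.

(a) Suppose $\gamma(z,z')\gamma(z',z'')/\gamma(z,z'')$ is $\mathcal V(z)\vee\mathcal V(z')\vee\mathcal V(z'')$-measurable. Then $\gamma(z,z')\equiv s(z')/s(z)\bmod\mathcal V(z)\vee\mathcal V(z')$ for some $s$.

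(b) Suppose $\phi(z')/\phi(z)$ is $\mathcal V(z)\vee\mathcal V(z')$-measurable. Then $\phi(z)\equiv m(t)\bmod\mathcal V(z)$ for some $m$.

*Proof.* (a) There is a measurable $\ell:G\to[0,1]^{\mathbb N}$ such that the given expression equals $\zeta(\lambda(z),\lambda(z'),\lambda(z''))$, where $\zeta$ is Borel and $\lambda(z)=(\ell(z+t_i))_{i=0}^n$.

Let $\nu_t$ be the law of $\lambda(z)$ for fixed $t$. By Lemma 1(a), $\nu_t$ is $\mathcal K^n$-measurable in $t$. It is therefore $\mathcal V(z)$-measurable, because $\chi(t_i)=\chi(z+t_i)/\chi(z)$ for every character $\chi$.

For almost every $t$ and independent $\lambda_0,\dots,\lambda_3$ of law $\nu_t$, we have almost surely
$$\zeta(\lambda_1,\lambda_2,\lambda_3)=\frac{\zeta(\lambda_0,\lambda_1,\lambda_2)\,\zeta(\lambda_0,\lambda_2,\lambda_3)}{\zeta(\lambda_0,\lambda_1,\lambda_3)}.$$
Choose a Borel map $J$ such that $J(\nu,u)$ has law $\nu$ when $u$ is uniform on $[0,1]$. By Fubini, there is a fixed $u_*$ for which the identity holds almost surely with $\lambda_0$ replaced by $\lambda_*=J(\nu_t,u_*)$.

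The function $\theta(z,z')=\zeta(\lambda_*,\lambda(z),\lambda(z'))$ is $\mathcal V(z)\vee\mathcal V(z')$-measurable. Also, $\gamma'=\gamma/\theta$ satisfies $\gamma'(z,z')\gamma'(z',z'')=\gamma'(z,z'')$ almost everywhere. Take $s(z)=\gamma'(z_*,z)$ for a typical $z_*$.

(b) In the same way, write $\phi(z')/\phi(z)=\zeta(\lambda(z),\lambda(z'))$. Choose $u_*$ so that $\zeta(\lambda_1,\lambda_2)=\zeta(\lambda_*,\lambda_2)/\zeta(\lambda_*,\lambda_1)$ almost surely. Then $\phi(z)/\zeta(\lambda_*,\lambda(z))$ does not depend on $z$. ∎

Write $\partial$ for the group coboundary:
$$\partial a(x,y)=\frac{a(x)a(y)}{a(x+y)},\qquad \partial m(x,y,w)=\frac{m(y,w)\,m(x,y+w)}{m(x+y,w)\,m(x,y)}.$$

**Proposition 9.** Let $F$ be a frame of rank one that is not null. Then $F\equiv m\bmod\mathcal W$ for some unimodular $m$ such that $\partial m$ is $\mathcal K^3$-measurable.

*Proof.* As in Lemma 7, $\mathbb E(\square F|\mathcal I)=\theta\,\square F$ with $\theta$ an $\mathcal R$-measurable function, and here $\theta\ne0$. Its support lies in $\mathcal R\cap\mathcal I$, and we may normalise $\theta$ to have modulus one there.

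Translations of $G^4$ preserve $\mathcal R$ and $\mathcal I$, and they preserve $\square F$ modulo $\mathcal R$. By (F1), we can patch together countably many translates of $\theta\,\square F$. This gives a unimodular, $\tau$-invariant function $\gamma$ with $\gamma\equiv\square F\bmod\mathcal R$. Write it as $\gamma(z,z';k)$, where $z=z_{00}$, $z'=z_{10}$ and $k=y_1-y_0$.

The function $\square F$ is multiplicative under horizontal and vertical concatenation of rectangles. So Lemma 6(c), on $3\times2$ and $2\times3$ grids, gives
$$\gamma(z,z';k)\gamma(z',z'';k)\equiv\gamma(z,z'';k) \tag{5}$$
modulo $\sigma(z,z+k,z',z'+k,z'',z''+k)$, and
$$\gamma(z,z';k)\gamma(z+k,z'+k;k')\equiv\gamma(z,z';k+k') \tag{6}$$
modulo $\sigma(z,z+k,z+k+k',z',z'+k,z'+k+k')$.

By (5) and Lemma 8(a),
$$\gamma(z,z';k)\equiv s(z';k)/s(z;k)\bmod\sigma(z,z+k,z',z'+k).$$
Put $\phi(z;k,k')=s(z;k)s(z+k;k')/s(z;k+k')$. By (6) and Lemma 8(b),
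$$\phi(z;k,k')\equiv m(k,k')\bmod\sigma(z,z+k,z+k+k')$$
for some $m$. The definition of $\phi$ gives the identity
$$\phi(z;k,k')\,\phi(z;k+k',k'')=\phi(z+k;k',k'')\,\phi(z;k,k'+k'').$$
Hence $\partial m(k,k',k'')$ is measurable in $\sigma(z,z+k,z+k+k',z+k+k'+k'')$. It equals its own average over $z$, so it is $\mathcal K^3$-measurable by Lemma 1(a).

Finally, fix a typical $(x_0,y_0)$ and put $z=x_0+y_0$. By (F3), as functions of $(h,k)$ modulo $\sigma(h,k,h+k)$,
$$F(h,k)\equiv F(x_0+h,y_0+k)\equiv\gamma(z,z+h;k)\equiv s(z+h;k)\equiv\phi(z;h,k)\equiv m(h,k).\qquad∎$$

### 3.4 Solving the cocycle equation

The following stability lemma combines Blum–Luby–Rubinfeld self-correction with an averaging argument.

**Lemma 10.** Let $A$ be a finite abelian group, and let $m:A^2\to S^1$ satisfy $\|\partial m-1\|_2\le\varepsilon<1/100$. Then there are $a:A\to S^1$ and a bilinear $b:A^2\to\mathbb T$ with $\|m-\partial a\cdot e(b)\|_1=O(\varepsilon)$. The implied constant is absolute.

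*Proof.* Define unitary operators on $L^2(A)$ by $\rho(h)u(x)=m(x,h)u(x+h)$. In the normalised Hilbert–Schmidt norm,
$$\mathbb E_{h,k}\|\rho(h)\rho(k)-m(h,k)\rho(h+k)\|\le\varepsilon.$$
The pseudometric $\mathrm d(X,Y)=\min_{|\lambda|=1}\|X-\lambda Y\|$ is bi-invariant. For each fixed $h$, both $\rho(h+v)^{-1}\rho(h+u)$ and $\rho(v)^{-1}\rho(u)$ have mean distance at most $\varepsilon$ from $\rho(u-v)$. So for some $v=v(h)$, the operator $\rho'(h)=\rho(h+v)\rho(v)^{-1}$ satisfies
$$\mathbb E_u\,\mathrm d\big(\rho'(h),\rho(h+u)\rho(u)^{-1}\big)\le2\varepsilon.$$
It follows that $\mathrm d(\rho'(h)\rho'(k),\rho'(h+k))\le6\varepsilon$ for all $h,k$. After rescaling each $\rho'(h)$, we also have $\mathbb E_h\|\rho'(h)-\rho(h)\|\le3\varepsilon$.

Choose $m'(h,k)\in S^1$ with $\|\rho'(h)\rho'(k)-m'(h,k)\rho'(h+k)\|\le6\varepsilon$. Then $\|m-m'\|_1\le16\varepsilon$, and associativity gives $|\partial m'-1|\le24\varepsilon$ everywhere.

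Write $\partial m'=e(\zeta)$ with $\zeta$ real and $|\zeta|\le6\varepsilon$. The additive coboundary of $\zeta$ is integer-valued and has size at most $30\varepsilon$, so it vanishes. Hence $\zeta$ is the coboundary of $\psi=\mathbb E_x\zeta(x,\cdot,\cdot)$, and $m'e(-\psi)$ is an exact 2-cocycle within $O(\varepsilon)$ of $m$. It is classical that every $S^1$-valued 2-cocycle on a finite abelian group is a coboundary times a bicharacter. ∎

We use two published facts about Moore's measurable group cohomology. It can be computed with either almost-everywhere-defined cochains or Borel cochains; see [AM].

- **(M1)** If $Z$ is a compact metrisable abelian group, every class in $H^3(Z,S^1)$ is pulled back from a Lie quotient of $Z$ [AM, Theorem B].
- **(M2)** $H^3(\mathbb T^r,S^1)\cong H^4(B\mathbb T^r,\mathbb Z)$, which is free abelian of rank $r(r+1)/2$ [AM, Theorems A and E].

Let $\kappa(s,t)=\{s\}+\{t\}-\{s+t\}\in\{0,1\}$. Then the cocycles
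$$(s,t,u)\mapsto e\big(s_i\,\kappa(t_j,u_j)\big),\qquad 1\le i\le j\le r, \tag{7}$$
form a basis in (M2). Indeed, restrict them to the $p$-torsion subgroup $(\mathbb Z/p)^r$. Up to sign they become the products $y_iy_j$ in $H^4((\mathbb Z/p)^r,\mathbb Z)$, where $y_i\in H^2$ is the class of the $i$th coordinate character. This group is an $\mathbb F_p$-vector space, and these products are linearly independent. So the classes (7) are independent modulo every prime, and hence form a basis.

**Proposition 11.** Suppose $|m|=1$ and $\partial m$ is $\mathcal K^3$-measurable. Then there are a Bohr set $B$, a locally bilinear $\beta$ on $B$, and a $\mathcal W$-measurable $w$ such that $m=w\,e(\beta)$ on $B\times B$.

*Proof.* The function $\partial m$ depends on a countable group of characters. It is therefore pulled back from a 3-cocycle on the compact dual $Z$ of that group. The natural map $G\to Z$ sends Loeb measure to Haar measure.

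We may multiply $m$ by unimodular $\mathcal K^2$-measurable functions, since $\mathcal K^2\subset\mathcal W$. By (M1), we may thus assume that $Z$ is the product of $\mathbb T^r$ and a finite group. Let $G_0$ be the internal finite-index subgroup that maps into $\mathbb T^r$, and let $\xi_1,\dots,\xi_r$ be the internal coordinate characters. By (7), we may further assume that on $G_0^3$
$$\partial m(x,y,z)=e\Big(\sum_j\chi_j(x)\,\kappa(\xi_j(y),\xi_j(z))\Big),$$
where each $\chi_j$ is an integer combination of the $\xi_i$. The discontinuities of $\kappa$ have measure zero, so the right side may be evaluated internally.

We trivialise this cocycle on a cover. Let $N=|G_0|$, a nonstandard integer, and put
$$G'=\{(x,t)\in G_0\times{}^*\mathbb T^r:Nt_j=\xi_j(x)\text{ for all }j\}.$$
This is an ultraproduct of finite abelian groups, and it surjects onto $G_0$. The integer-valued functions $n_j(x,t)=N\{t_j\}-\{\xi_j(x)\}$ satisfy
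$$n_j(y'+z')-n_j(y')-n_j(z')\equiv\kappa(\xi_j(y),\xi_j(z))\pmod N,$$
where primes denote lifts to $G'$. Since $N\chi_j=0$, the function $m_0(x',y')=e\big(\sum_jn_j(y')\chi_j(x)\big)$ has the same coboundary as the lift of $m$. Apply Lemma 10 along the ultrafilter to $m/m_0$. We obtain an internal $a$ and an internal bilinear $b$ with
$$m(x,y)=m_0(x',y')\,\partial a(x',y')\,e(b(x',y'))\quad\text{for almost all }(x',y')\in G'^2. \tag{8}$$

To descend, let $\tilde\xi_j(x)\in(-\frac12,\frac12]$ represent $\xi_j(x)$, and put $\iota(x)=(x,\tilde\xi(x)/N)$. Choose a Bohr set $B\subset G_0$ on which every $|\tilde\xi_j|<1/10$. Then $\iota(x+y)=\iota(x)+\iota(y)$ for $x,y\in B$.

By Fubini, there are $u,v\in\ker(G'\to G_0)$ such that (8) holds at $(\iota(x)+u,\iota(y)+v)$ for almost all $(x,y)\in B^2$. We examine its three factors.

- Modulo $N$, the value $n_j(\iota(y)+v)$ depends only on the sign of $\tilde\xi_j(y)$. So the factor $m_0$ is $\mathcal P$-measurable.
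- The factor $\partial a$ is a product of functions of $x$, $y$ and $x+y$.
- The last factor is $e(b(\iota x,\iota y))$ times a function of $x$ and a function of $y$.

Take $\beta(x,y)=b(\iota x,\iota y)$. ∎

### 3.5 Proofs of Theorem 4 and Theorem A

Let $F$ be a frame of rank one that is not null. By Propositions 9 and 11, some $F\bar\Phi_\beta$ agrees with a $\mathcal W$-measurable function on $B'\times B'$, where $B'$ is the Bohr set on which $x^\flat=x$. So $F\bar\Phi_\beta$ is not orthogonal to $L^2(\mathcal W)$, and Lemma 2 gives $F\equiv\Phi_\beta\bmod\mathcal W$. Together with Lemma 7, this shows that **every function $wU_{ij}$ in Lemma 5 is either null or $\mathcal S$-measurable.**

Now let $f$ be bounded with $\mathbb E(f|\mathcal S)=0$. Let $Df$ be its dual function, obtained by averaging over the other seven vertices of the cube, so that $\langle f,Df\rangle=\|f\|_*^8$. By the Gowers–Cauchy–Schwarz inequality, $Df$ is orthogonal to every null function. By the forward implication, so is $\mathbb E(Df|\mathcal S)$.

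Thus $f'=Df-\mathbb E(Df|\mathcal S)$ is orthogonal both to null functions and to $L^2(\mathcal S)$. By Lemma 5, $f'$ is null, so it is orthogonal to itself. Hence $Df$ is $\mathcal S$-measurable, and $\|f\|_*^8=\langle f,Df\rangle=0$. This proves Theorem 4.

Suppose Theorem A fails for some $\delta$, and take an ultraproduct of counterexamples with $\eta=1/n$. The limit function is not null. By Theorem 4, it correlates with some $a(x)b(y)c(x+y)\Phi_\beta(x,y)$, and it still does so on some product of two cells of the chart. Translate these cells to the origin, and absorb their indicators into $a$ and $b$. Łoś's theorem now gives a contradiction. For $\mathbb F_p^n$, use Lemma 3(d) instead of restricting to cells. ∎

## 4. Popular differences

Let $f:G^2\to[0,1]$ have mean $\alpha$. Write $p=(x,y)$ and
$$p_1=(x,y),\quad p_2=(x+d,y),\quad p_3=(x,y+d),\quad p_4=(x+d,y+d).$$
For a Bohr set $B$, put $\Lambda_B(f_1,\dots,f_4)=\mathbb E_{p\in G^2,\,d\in B}\prod_if_i(p_i)$. Limits in $B$ are taken along the directed set of shrinking Bohr sets.

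**Proposition 12.** If $G$ is odd, then $\liminf_B\Lambda_B(f,f,f,f)\ge\alpha^8$. If $2G=0$, the same holds with $\alpha^{16}$.

### 4.1 Reductions valid in every group

Let $\mathcal S^+=\mathcal S$, and let $\mathcal S^-$ be its image under $y\mapsto-y$. By Lemma 3(a), $\mathcal S^-$ is generated by $\sigma(x,y,x-y)$ and the bilinear phases.

For 1-bounded $f_i$, the usual three applications of Cauchy–Schwarz bound $|\Lambda_G(f_1,\dots,f_4)|$ by the directional norm of any one $f_i$, along the three directions from $p_i$ to the other vertices. This is $\|f_i\|_*$ for $i=2,3$, and the reflected norm for $i=1,4$. A character of $d$ can be absorbed into $f_1$ and $f_2$ without changing these norms, and $1_B$ is an $L^2$ limit of combinations of characters. So Theorem 4 gives, for every $B$,
$$\Lambda_B(f,f,f,f)=\Lambda_B(f^-,f^+,f^+,f^-),\qquad f^\pm=\mathbb E(f|\mathcal S^\pm). \tag{9}$$

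The six lines through pairs of vertices have coordinates
$$(L_1,\dots,L_6)=(x,\ x+d,\ y,\ y+d,\ x-y,\ x+y+d).$$

**Lemma 13.** Let $u_1,\dots,u_6$ be bounded, and let $w(x,y,d)$ be bounded and $\mathcal K^3$-measurable.

(a) The average $\mathbb E\,w\prod_ju_j(L_j)$ is unchanged on replacing each $u_j$ by $\mathbb E(u_j|\mathcal K)$.

(b) Let $\Phi_1,\dots,\Phi_4$ be bilinear phases with $\mathbb E\,w\prod_ju_j(L_j)\prod_i\Phi_i(p_i)\ne0$. Then $\Phi_2\Phi_4$, $\Phi_3\Phi_4$ and $\Phi_1\Phi_3$ are $\mathcal W$-measurable.

*Proof.* We may take $w$ to be a character, and absorb it into $u_1,u_2,u_3$.

(a) Consider the line through $p_i$ and $p_j$, and let $p_k,p_l$ be the other two vertices. There are two directions in $(x,y,d)$-space that vary $d$ while fixing $p_k$ and $p_l$ respectively. Each of the other five lines is constant in one of these directions, and the chosen line moves with coefficient $\pm1$ in both. Two applications of Cauchy–Schwarz bound the average by a constant times the $U^2$ norm of the function on the chosen line. That norm vanishes on functions orthogonal to $L^2(\mathcal K)$.

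(b) Fix $x$, and use the variables $(x',y)$ with $x'=x+d$. All the $u_j(L_j)$, as well as $\Phi_1(p_1)$ and $\Phi_3(p_3)$, are measurable in $\sigma(x',y,x'+y)$. The remaining factor is
$$\Phi_2(x',y)\,\Phi_4(x',x'+y-x)\equiv(\Phi_2\Phi_4)(x',y)\bmod\mathcal W,$$
by Lemma 3(b). So $\Phi_2\Phi_4$ is not orthogonal to $L^2(\mathcal W)$, and Lemma 2 applies. For $\Phi_3\Phi_4$ fix $y$, and for $\Phi_1\Phi_3$ fix $x+d$. In both cases use the variables $(x,y+d)$ and argue in the same way. ∎

### 4.2 Odd groups

The next lemma is a form of the Green–Tao symmetry argument [GT1].

**Lemma 14.** Let $G$ be odd and $\omega$ alternating. If $\Phi=\Phi_\omega$ is $\mathcal W$-measurable, then it is $\mathcal K^2$-measurable.

*Proof.* We have $\mathbb E\,\Phi(x,y)a(x)b(y)c(x+y)\ne0$ for some bounded $a,b,c$. Hence
$$\mathbb E_t\big|\mathbb E_x\,\Phi(x,t-x)a(x)b(t-x)\big|^2>0.$$
Expand the square with variables $x,x'$, and substitute $t=x+x'+u$. For some $u$, the function $\Phi(x,x'+u)\overline{\Phi(x',x+u)}$ then correlates with a product of a function of $x$ and a function of $x'$. By antisymmetry and Lemma 3(a), this function is congruent to $\Phi(x,x')^2$ modulo $\mathcal P$. So $\Phi^2$ is $\mathcal P$-measurable by Lemma 2, and so is $\Phi$ by Lemma 3(c). Thus $\Phi\in L^2(G)\otimes L^2(G)$.

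By (1), translating a row $\Phi(x,\cdot)$ by $d$ multiplies it by a constant, up to an $L^2$ error that tends to zero with $d$. Its translates are therefore precompact, and it is $\mathcal K$-measurable by Lemma 1(b). The same holds for columns. Hence $\Phi\in L^2(\mathcal K)\otimes L^2(\mathcal K)$. ∎

Fix $\varepsilon>0$. By Lemma 3 and martingale approximation, we can choose

- alternating forms $\omega=(\omega_1,\dots,\omega_k)$ with a common Bohr set and chart, and
- a finitely valued measurable *label* $\ell$ on $G$,

such that, with $\varphi(p)=\omega(x^\flat,y^\flat)\in\mathbb T^k$, each $f^\pm$ is within $\varepsilon$ in $L^2$ of a function of $\ell(x)$, $\ell(y)$, $\ell(x\pm y)$ and $\varphi(p)$.

Let $\nu_t$ be the conditional law of $\ell(t)$ given $\mathcal K$. Put $z(p)=(\nu_{x-y},\nu_{x+y})$, which is $\mathcal K^2$-measurable, and define
$$D^\pm(p)=\big(z(p),\,\ell(x),\,\ell(y),\,\ell(x\pm y),\,\varphi(p)\big).$$
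These maps are $\mathcal S^\pm$-measurable and take values in a compact metric space. Write $\mathbb E(f|D^\pm)=F_\pm(D^\pm)$, with $F_\pm$ Borel and $[0,1]$-valued. Then
$$\|f^\pm-F_\pm(D^\pm)\|_2\le\varepsilon. \tag{10}$$

Let $\Gamma=\{n\in\mathbb Z^k:e(n\cdot\varphi)\text{ is }\mathcal K^2\text{-measurable}\}$. Its annihilator $H\le\mathbb T^k$ plays the role of the Mackey group.

**Lemma 15 (limit formula).** Choose $p=(x,y)$ uniformly. Given $p$, choose independently
$$a,a'\sim\nu_x,\qquad b,b'\sim\nu_y,\qquad c\sim\nu_{x-y},\qquad c'\sim\nu_{x+y},$$
and Haar-distributed $s,s',t,t'\in H$. As $B$ shrinks, the joint law of $D^-(p_1),D^+(p_2),D^+(p_3),D^-(p_4)$, with $d$ uniform in $B$, converges weakly to the joint law of
$$\begin{aligned}&(z(p),a,b,c,\ \varphi(p)+s+t),&&(z(p),a',b,c',\ \varphi(p)+s'+t),\\ &(z(p),a,b',c',\ \varphi(p)+s+t'),&&(z(p),a',b',c,\ \varphi(p)+s'+t').\end{aligned}$$

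*Proof.* It suffices to test against functions
$$\prod_i\psi_i(z(p_i))\ \prod_ju_j(L_j)\ e\Big(\sum_in_i\cdot\varphi(p_i)\Big),$$
where $\psi_i$ is continuous, $u_j$ is a function of the label, and $n_i\in\mathbb Z^k$.

Suppose first that the congruences $n_1\equiv n_4\equiv-n_2\equiv-n_3\pmod\Gamma$ do not all hold. Then the average is zero for every $B$, by Lemmas 13(b) and 14. It is also zero in the proposed limit, by integration over $s,s',t,t'$.

Now suppose that they hold. The test function can be written as
$$\prod_iw_i(p_i)\ \prod_ju_j(L_j)\ e\big(n_4\cdot[\varphi(p_1)-\varphi(p_2)-\varphi(p_3)+\varphi(p_4)]\big),$$
with each $w_i$ bounded and $\mathcal K^2$-measurable. By (1), the bracket equals $\omega(d,d)=0$ outside a set whose measure tends to zero. So we may drop the last factor.

By Lemma 13(a), we may next replace each $u_j$ by $\tilde u_j=\mathbb E(u_j|\mathcal K)$. By continuity of translation, we may then put $d=0$. The limit is
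$$\mathbb E_p\prod_i\psi_i(z(p))\ \prod_j\tilde u_j(L_j(x,y,0))\ e\Big(\sum_in_i\cdot\varphi(p)\Big),$$
which is the value in the proposed law. ∎

The four marginals do not depend on $B$, so the limit has the same marginals. Approximating $F_\pm$ in $L^1$ by continuous functions, we may therefore apply Lemma 15 to the product $F_-\otimes F_+\otimes F_+\otimes F_-$.

*Proof of Proposition 12 for odd $G$.* We use an elementary inequality. Let $X,X',Y,Y'$ be independent, with $X'$ distributed as $X$ and $Y'$ as $Y$. For $[0,1]$-valued kernels $k_i$,
$$\mathbb E\,k_1(X,Y)k_2(X',Y)k_3(X,Y')k_4(X',Y')\ \ge\ \big(\mathbb E\,K(X,Y)\big)^4 \tag{11}$$
whenever $0\le K\le\min_ik_i$. Indeed, replace each $k_i$ by $K$ and apply Cauchy–Schwarz twice.

In the limit law, condition on $p,c,c'$. Take $X=(a,s)$, $X'=(a',s')$, $Y=(b,t)$, $Y'=(b',t')$, and
$$k_1=k_4=F_-(z(p),a,b,c,\psi),\qquad k_2=k_3=F_+(z(p),a,b,c',\psi),$$
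where $\psi=\varphi(p)+s+t$. Apply (11) with $K=k_1k_2$, and then Jensen's inequality. The limiting count is at least $(\mathbb E\,k_1k_2)^4$.

Given $(z(p),a,b,\psi)$, the labels $c$ and $c'$ are independent, with laws specified by $z(p)$. The tuple $(z(p),a,b,c,\psi)$ has the law of $D^-$, and $(z(p),a,b,c',\psi)$ has the law of $D^+$. By the tower property, $\mathbb E_cF_-$ and $\mathbb E_{c'}F_+$ therefore both represent
$$f_0=\mathbb E\big(f\mid z(p),\ell(x),\ell(y),\varphi(p)\big).$$
Thus $\mathbb E\,k_1k_2=\mathbb Ef_0^2\ge\alpha^2$. By (9) and (10), $\liminf_B\Lambda_B(f,f,f,f)\ge\alpha^8-4\varepsilon$. Let $\varepsilon\to0$. ∎

### 4.3 Characteristic two

Now suppose $2G=0$, so that $\mathcal S^+=\mathcal S^-$. By Lemma 3(d), we can take $\varphi:G^2\to\mathbb F_2^k$ to be globally bilinear. Deleting redundant coordinates, we arrange that $(-1)^{n\cdot\varphi}$ is not $\mathcal W$-measurable for any $n\neq0$.

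Choose the label $\ell$ so that (10) holds and so that $\ell(t)$ determines $q(t)=\varphi(t,t)$. We also write $q$ for the resulting function of the label. Here $F_+=F_-=:F$. Bilinearity gives
$$\sum_{i=1}^4\varphi(p_i)=q(d)=\sum_{j=1}^6q(L_j). \tag{12}$$

We repeat the proof of Lemma 15. By Lemma 13(b), only test functions with $n_1=n_2=n_3=n_4$ contribute. For these, (12) absorbs the phase into the $u_j$. So in the limit, $p$ and the labels are distributed as before, and the four values $\varphi_i$ are uniform subject to
$$\sum_i\varphi_i=q(a)+q(a')+q(b)+q(b')+q(c)+q(c').$$

To parametrise this law, take $s,s',t,t'$ uniform in $\mathbb F_2^k$, and take $r_1,\dots,r_4$ uniform subject to $\sum r_i=q(c)+q(c')$. Put
$$\begin{aligned}\varphi_1&=s+t+r_1+q(a)+q(b),&\varphi_2&=s'+t+r_2,\\ \varphi_4&=s'+t'+r_4+q(a')+q(b'),&\varphi_3&=s+t'+r_3.\end{aligned}$$
Condition on $p,c,c'$ and the $r_i$. Apply (11), with $X,X',Y,Y'$ as before and $K=k_1k_2k_3k_4$, and then Jensen's inequality. The limiting count is at least $I^4$, where
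$$I=\mathbb E\,F(c,\psi_1)F(c',\psi_2)F(c',\psi_3)F(c,\psi_4).$$
Here the common arguments $z(p),a,b$ are suppressed, and the $\psi_i$ are uniform subject to $\sum\psi_i=q(c)+q(c')$.

Condition on $v=\psi_1+\psi_4+q(c)=\psi_2+\psi_3+q(c')$, which is uniform and independent of $p$ and the labels. Since $c$ and $c'$ have the same conditional law,
$$I=\mathbb E_{p,a,b,v}\Big(\mathbb E_{c,\psi}F(c,\psi)F(c,\psi+v+q(c))\Big)^2\ge\Big(\mathbb E_{p,a,b,c}\big(\mathbb E_\psi F(c,\psi)\big)^2\Big)^2\ge\alpha^4.$$
By (9) and (10), this completes the proof of Proposition 12. ∎

### 4.4 Proof of Theorem B

Suppose part 1 fails for some $\varepsilon$, and take an ultraproduct of counterexamples with $\eta=1/n$. Then $S_f(d)\le\alpha^8-\varepsilon$ for almost every $d\in B(\{\xi\},\varepsilon)$. Every smaller Bohr set $B$ has positive measure, so $\Lambda_B(f,f,f,f)\le\alpha^8-\varepsilon$. This contradicts Proposition 12. Part 3 follows in the same way.

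For part 2, let $M\in\{N,N+1\}$ be odd, and regard $A$ as a subset of $(\mathbb Z/M\mathbb Z)^2$. Apply part 1 with $\xi(d)=d/M$ and with $\varepsilon/10$ in place of $\varepsilon$. For large $N$, we obtain an integer $d\ne0$ with $|d|<\varepsilon M/10$ for which $A$ contains at least $(\alpha^8-\varepsilon/5)M^2$ squares modulo $M$. At most $2|d|M$ of them wrap around, and the rest are squares in $[N]^2$. ∎
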